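\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lw}{\mathrm{lw}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\title{On the existence and stability of solitary waves\\ on inviscid boundary layers and round jets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the incompressible Euler equations for planar flow along a wall and for axisymmetric flow without swirl. The undisturbed flow is parallel, and its profile is any non-constant, bounded, Lipschitz, concave function of the distance from the wall or of the squared distance from the axis. Examples are the layer of uniform vorticity, the Blasius boundary layer, and the parabolic, Gaussian and Schlichting jets. By minimising a noncoercive energy we prove that each such flow carries solitary waves of every positive momentum. At small momentum they converge to the Benjamin--Ono soliton (planar case) or the Korteweg--de Vries soliton (axisymmetric case), and at large momentum to Sadovskii vortices or Hill's vortex. For each momentum the set of these waves is nonlinearly stable for all time, among flows with the same symmetry and sign of vorticity.
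\end{abstract}

\section{Introduction}\label{sec:intro}

The subject of this paper is the Euler equation
\begin{equation}\label{eq:euler}
\omega_t+\psi_y\omega_x-\psi_x\omega_y=0,\qquad \omega=A\psi:=\psi_{yy}+a(y)\psi_{xx},\qquad \psi|_{y=0}=0
\end{equation}
in the half-plane $\Pi=\{(x,y):y>0\}$. Two cases are treated together.
\begin{itemize}
\item[] $d=2$: planar flow. The distance from the wall is $r=y$, $a=1$, and $\omega$ is the clockwise vorticity.
\item[] $d=3$: axisymmetric flow without swirl in $\R^3$. The distance from the axis is $r=\sqrt{2y}$, $a=1/(2y)$, and $r\omega$ is the clockwise azimuthal vorticity.
\end{itemize}
In both cases the velocity has components $(\psi_y,-\sqrt a\,\psi_x)$ in the directions of $x$ and $r$. Every parallel flow $\psi=\Psi(y)$ is a solution, and we write $U=\Psi'$ and $\Omega=U'$. A \emph{solitary wave} on this flow is a solution $\psi=\Psi(y)-\phi(x+ct,y)$, $\phi\neq0$, whose velocity tends to $(U,0)$ at infinity.

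The simplest example is $U(y)=\min(y,1)$, which describes a layer of uniform vorticity or, in a moving frame, a parabolic jet. Zhuk \& Ryzhov~\cite{ZR} and Smith \& Burggraf~\cite{SB} showed formally that long inviscid disturbances of a boundary layer obey the Benjamin--Ono equation, and Broadbent \& Moore~\cite{BM} computed steep waves on the uniform layer. Higuera \& Jim\'enez~\cite{HJ} then found numerically a family of solitary waves for this example in each geometry. Their planar family runs from the Benjamin--Ono soliton to one half of a touching vortex pair (a Sadovskii vortex). Their axisymmetric family runs from a logarithmically rescaled Korteweg--de Vries soliton to Hill's spherical vortex. To our knowledge it has not been proved that these waves exist, even at small amplitude, or that they are stable.

The closest rigorous result is due to Matthies, Sewell \& Wheeler~\cite{MSW}, who construct small solitary waves with piecewise constant vorticity in a channel of finite width by spatial dynamics. Flexibility and rigidity of steady flows in a channel are also studied in~\cite{GLQ,HXZ}, and Hamel \& Nadirashvili~\cite{HN} show that smooth steady flows in a half-plane are parallel if their speed is bounded above and away from zero. Nonlinear stability is known for isolated vortices in otherwise irrotational fluid: see Burton, Nussenzveig Lopes \& Lopes Filho~\cite{BNL} and Abe \& Choi~\cite{AC} for vortex pairs, Choi~\cite{Choi} for Hill's vortex, and Abe \emph{et al.}~\cite{ACJSW} for Sadovskii vortices, whose existence was proved in~\cite{CJS,HT}. Here we prove existence and stability over the whole range of momenta, identify both limits, and do so for the following class of profiles.

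\medskip\noindent
{\bf Assumption.} {\it The function $U:[0,\infty)\to\R$ is concave, bounded, Lipschitz and not constant.}
\medskip

This covers the Blasius profile ($d=2$) and the Gaussian and Schlichting jets $1-U=e^{-y}$ and $1-U=(1+y/2)^{-2}$ ($d=3$). After a Galilean transformation and a change of units we have
\[
U(0)=0,\qquad \Omega(0)=1,\qquad U(\infty)=1,
\]
where $\Omega$ is taken to be right-continuous. For $s>0$ let $Y(s)$ be the length of the interval $\{\Omega>s\}$. Then $Y(s)=0$ for $s\geq1$, $\int_0^\infty Y\dd s=1$ and $y\Omega(y)\leq1$.

Given a bounded function $\omega\geq0$ on $\Pi$, write
\[
\zeta=\omega-\Omega=\int_0^\infty\zeta_s\dd s,\qquad \zeta_s=\one_{\{\omega>s\}}-\one_{\{y<Y(s)\}}.
\]
Since $\zeta_s$ has the sign of $y-Y(s)$, the densities
\[
q(y,\omega)=\int_0^\infty(y-Y(s))\zeta_s\dd s,\qquad p(y,\omega)=\int_0^\infty\big(\Psi(y)-\Psi(Y(s))\big)\zeta_s\dd s
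\]
satisfy $0\leq p\leq q$. Both are convex in $\omega$ because $Y$ is non-increasing. Let $\phi=\phi_\omega$ solve $-A\phi=\zeta$, $\phi|_{y=0}=0$, and define
\[
\Q(\omega)=\int_\Pi q,\qquad \PP(\omega)=\int_\Pi p,\qquad \K(\omega)=\frac12\int_\Pi(\phi_y^2+a\phi_x^2),\qquad \E=\PP-\K.
\]
We call $\Q$ the momentum and $\E$ the energy. Up to sign they are the pseudomomentum and pseudoenergy of Arnold's stability theory (McIntyre \& Shepherd~\cite{MS}). We work in the sets
\[
X_M=\{\omega:0\leq\omega\leq M,\ \Q(\omega)<\infty\},\quad M\geq1,\qquad X=X_1,
\]
with the metric
\[
\dist(\omega,\tilde\omega)=\int_\Pi\int_0^\infty|y-Y(s)|\,|\zeta_s-\tilde\zeta_s|\dd s .
\]
For the uniform layer and $M=1$ this is $\int_\Pi|y-1||\omega-\tilde\omega|$. Convergence in $X_M$ implies convergence of the velocity disturbance in $L^2\cap L^\infty$ (Section~\ref{sec:prelim}).

The long-wave models appear when the parallel flow is lifted by a slowly varying amount, so that $\omega=\Omega(y-\eta(x))$ with $\eta(x)=\alpha w(x/L)$. For small $\mu>0$ define a small amplitude $\alpha$ and a large length $L$ by
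\begin{equation}\label{eq:scales}
\alpha^2L=\mu,\qquad \alpha=\begin{cases}L^{-1},&d=2,\\ L^{-2}\log L,&d=3.\end{cases}
\end{equation}
Then $\Q=\frac12\mu\int w^2$ and, formally, $\E\approx\alpha\mu\,\E_\lw(w)$, where
\[
\E_\lw(w)=\frac12\int_\R|k|^{d-1}|\hat w|^2\dd k-\frac16\int_\R w^3\dd x
\]
and the Fourier transform is unitary. This is the Benjamin--Ono ($d=2$) or Korteweg--de Vries ($d=3$) energy. We use the following known result (see Albert~\cite{Albert} for compactness and Amick \& Toland~\cite{AT} for uniqueness when $d=2$).

\begin{theorem}\label{thm:model}
Set
\[
\begin{array}{llll}
\gamma=1,&\nu=(4\pi)^{-1},&w_\lw(x)=4\nu/(1+\nu^2x^2)&\text{if }d=2,\\[1mm]
\gamma=\frac23,&\nu=12^{-2/3},&w_\lw(x)=3\nu\operatorname{sech}^2(\frac12\sqrt\nu\,x)&\text{if }d=3.
\end{array}
\]
The infimum of $\E_\lw$ over $\{w\in H^{(d-1)/2}(\R):\frac12\int w^2=m\}$ is $m^{1+\gamma}I_\lw$, where $I_\lw=-\nu/(1+\gamma)$. For $m=1$ every minimising sequence has a subsequence which, after translations, converges in $H^{(d-1)/2}(\R)$ to $w_\lw$.
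\end{theorem}

Returning to the exact problem, let
\[
I_\mu=\inf\{\E(\omega):\omega\in X,\ \Q(\omega)=\mu\}
\]
and let $D_\mu$ be the set of minimisers. For $c\geq0$ put $\Psi_c(y)=\Psi(y)+cy$ and $U_c=U+c$, and define $\Gamma_c$ by $\Gamma_c(\Psi_c(y))=\Omega(y)$ for $y\geq0$ and $\Gamma_c=1$ on $(-\infty,0)$.

\begin{theorem}[Existence]\label{thm:main}
Let $\mu>0$ be arbitrary.
\begin{itemize}
\item[(i)] The set $D_\mu$ is not empty. For each $\omega\in D_\mu$ there is a speed $c>0$ such that
\begin{equation}\label{eq:steady}
\omega=\Gamma_c(\Psi_c-\phi),
\end{equation}
and $\Psi(y)-\phi(x+ct,y)$ is a solitary wave with H\"older continuous velocity. One has $\omega\geq\Omega$ and $\phi>0$. After a translation $\omega$ and $\phi$ are even in $x$ and non-increasing for $x>0$. The region $\{\Psi_c-\phi<0\}$, whose fluid travels with the wave, is bounded and not empty.
\item[(ii)] Every sequence $\{\omega_n\}\subset X$ with $\limsup\Q(\omega_n)\leq\mu$ and $\limsup\E(\omega_n)\leq I_\mu$ has a subsequence which, after translations in $x$, converges in $X$ to an element of $D_\mu$.
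\end{itemize}
\end{theorem}

The plan of the proof comes from the work of Ehrnstr\"om, Groves \& Wahl\'en~\cite{EGW} on equations of Whitham type. They minimise a noncoercive energy at fixed momentum within a bounded set of a stronger norm. A long-wave test function brings the infimum below the threshold set by linear waves, and strict subhomogeneity and concentration-compactness~\cite{Lions} then give existence and stability. The analogy is close: for the uniform planar layer with boundary $y=1+\eta(x)$, the quadratic part of $\E$ is $\frac12\int(1-m(k))|\hat\eta|^2\dd k$, where $m(k)=(1-e^{-2|k|})/(2|k|)$ is a smoothing symbol with a strict maximum at the origin. Extremising energy at fixed impulse over vorticity distributions goes back to Benjamin~\cite{Benjamin}, and a related principle for stratified fluids is used by Turkington, Eydeland \& Wang~\cite{TEW}.

Three features of the Euler equation allow us to dispense with both the smallness and the conditional nature of the results in~\cite{EGW}. First, their ball in $H^1$ is replaced by the constraint $0\leq\omega\leq1$. The flow preserves this constraint, and a minimiser which saturates it is still a travelling wave (Section~\ref{sec:minimisers}), so that no penalisation is needed. Second, an exact identity on lines $x=\text{const}$ identifies the threshold without any expansion (Section~\ref{sec:prelim}). It applies to rough profiles and remains valid as $c\to0$, when a critical layer forms at $y=0$. Third, strict subhomogeneity follows at every momentum by stretching the $x$ variable (Section~\ref{sec:sub}). These facts are combined in Section~\ref{sec:cc}.

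In Section~\ref{sec:conseq} we draw three consequences. As $\mu\to0$ the even elements of $D_\mu$ satisfy
\[
\alpha^{-1}\phi(L\,\cdot\,,y)\to U(y)w_\lw\ \text{ in }L^2(\R),\qquad c/\alpha\to\nu
\]
(Theorem~\ref{thm:small}). As $\mu\to\infty$ the rescaled waves converge in the energy norm to Sadovskii vortices or to Hill's vortex (Theorem~\ref{thm:large}). Finally, a solution of~\eqref{eq:euler} which starts near $D_\mu$ stays near $D_\mu$ for all $t\in\R$ (Theorem~\ref{thm:stab}). We do not prove that the minimiser is unique up to translation or that it depends continuously on $\mu$, so stability refers to the set $D_\mu$. As in~\cite{BNL,AC,Choi}, the perturbed flows have the symmetry of the wave and satisfy $\omega\geq0$.

\section{Preliminaries}\label{sec:prelim}

\subsection*{Functional-analytic setting}

Integrals are over $\Pi$ with respect to $\mathrm{d}x\dd y$ unless the integrand or notation indicates otherwise. Let $H$ be the completion of $C_c^\infty(\Pi)$ in the norm $\|f\|^2=\int(f_y^2+af_x^2)$. Put $\sigma=\frac23$ if $d=2$ and $\sigma=\frac7{10}$ if $d=3$.

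\begin{proposition}\label{prop:basic}
Let $f\in H$.
\begin{itemize}
\item[(i)] If $m\geq2$ and $\beta=2+\frac14(d-2)(m-2)$, then $\int|f|^my^{-\beta}\leq C_m\|f\|^m$.
\item[(ii)] If $|g|\leq1$, $t\geq0$, $\Lambda>0$ and $N=\int|y-t||g|$, then
\[
\int_{y<\Lambda t}|gf|\leq2(\Lambda tN)^{1/2}\|f\|,\qquad\int_{y>2t}|gf|\leq CN^\sigma\|f\|.
\]
\item[(iii)] For $\omega\in X_M$ the function $\zeta f$ is integrable, $\phi_\omega\in H$ is well defined, and
\[
\|\phi_\omega-\phi_{\tilde\omega}\|\leq C_M\big(\dist(\omega,\tilde\omega)^{1/2}+\dist(\omega,\tilde\omega)^\sigma\big),\qquad\omega,\tilde\omega\in X_M.
\]
In particular $\Q$ and $\E$ are bounded and uniformly continuous on bounded subsets of $X_M$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) The case $m=2$ is Hardy's inequality. Tile $\Pi$ by the boxes $[j\ell,(j+1)\ell]\times[\ell^{d-1},(2\ell)^{d-1}]$ with $j\in\mathbb Z$ and $\ell\in2^{\mathbb Z}$. On each box $B$, scaling and Sobolev's inequality give
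\[
\int_B|f|^my^{-\beta}\leq C_m\Big(\int_B(f_y^2+af_x^2+y^{-2}f^2)\Big)^{m/2}.
\]
Now sum over the boxes.

(ii) The function $n(x)=\int|g|\dd y$ satisfies $\frac14n^2\leq\int|y-t||g|\dd y$, so that $\|n\|_{L^2}\leq2N^{1/2}$. The first estimate follows because $|f(x,y)|\leq y^{1/2}\|f_y(x,\cdot)\|_{L^2}$. For the second take $m=1/(1-\sigma)$, for which $\beta=m-1$, and use H\"older's inequality together with $\int_{y>2t}y|g|\leq2N$.

(iii) Apply (ii) with $g=\zeta_s-\tilde\zeta_s$, $t=Y(s)$ and $\Lambda=2$, and integrate over $s\in(0,M)$, using $\int Y\dd s=1$. This bounds $\int|\omega-\tilde\omega||f|$. Since $\dist(\omega,\Omega)=\Q(\omega)$, the Riesz representation theorem gives $\phi_\omega$. The functionals $\Q$ and $\PP$ are $1$-Lipschitz.
\end{proof}

We regard the velocity disturbance $v=(-\phi_y,\sqrt a\,\phi_x)$ as a divergence-free field in $L^2(\R^d)$, reflecting it in the wall if $d=2$. Its curl has modulus $a^{-1/2}|\zeta|$. (For $d=3$ the axis has zero capacity and so does not contribute.)

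\begin{proposition}[Regularity]\label{prop:reg}
The functions $v$ and $\phi/y$ are bounded and H\"older continuous in $(x,r)$, uniformly over bounded subsets of $X_M$, and they vanish at infinity. Moreover $\sup_x|\phi(x,y)|/y\to0$ as $y\to\infty$, uniformly over such subsets.
\end{proposition}

\begin{proof}
If $d=2$, or if $d=3$ and $r\leq4$, then $\curl v$ is bounded, and interior elliptic estimates give the bounds for $v$. Since $Y(s)\leq y/2$ for $s\geq\Omega(y/2)$, we have
\begin{equation}\label{eq:zetabound}
|\zeta|\leq\Omega(y/2)+\min(M,2q/y).
\end{equation}
For $d=3$ it follows that $\int|r\zeta|^3\dd x\dd r\leq C_M(1+\Q(\omega))$ on each unit disc in $\{r>1\}$. In the $(x,r)$-plane $v$ has curl of modulus $r|\zeta|$ and divergence of modulus at most $|v|/r$. Hence $v$ is uniformly bounded in $W^{1,3}\subset C^{1/3}$ on the concentric discs of radius $\frac12$. The bounds pass to $\phi/y=\int_0^1\phi_y(x,ty)\dd t$.

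The decay statements follow from uniform continuity, since $v\in L^2$ and $\int y|\phi/y|^m\leq C\|\phi\|^m$ for $m=1/(1-\sigma)$.
\end{proof}

\subsection*{A lower bound for the energy}

For $c\geq0$ define
\[
B_c(t)=\tfrac12c^2+\int_0^1\min\{t,\Psi_c(Y(s))\}\dd s .
\]
This function is concave and Lipschitz, and its right derivative is $\Gamma_c$. Thus $B_c(\Psi_c(y))=\frac12U_c(y)^2$ for $y\geq0$, and $B_c(t)=\frac12c^2+t$ for $t\leq0$. Given $\omega\in X$, set
\[
\chi=\Psi_c-\phi,\qquad F=B_c(\Psi_c)-B_c(\chi)-\Omega\phi\geq0,
\]
\[
J(x)=\int_0^\infty\big(\tfrac12\phi_y^2-F\big)\dd y,\qquad\T(\omega)=\int a\phi_x^2 .
\]
We write $t^\pm=\max(\pm t,0)$. Part (ii) of the next lemma uses the completion of squares familiar from the theory of phase transitions~\cite{Modica}.

\begin{lemma}\label{lem:column}
Let $\omega\in X$ and $c\geq0$.
\begin{itemize}
\item[(i)] One has $\phi\zeta-p-cq\leq F$ at each point. Equality holds if and only if, for almost every $s\in(0,1)$,
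\begin{equation}\label{eq:levels}
\omega>s\ \text{ if }\ \chi<\Psi_c(Y(s)),\qquad\omega\leq s\ \text{ if }\ \chi>\Psi_c(Y(s)).
\end{equation}
Consequently
\begin{equation}\label{eq:lower}
\E(\omega)+c\Q(\omega)\geq\tfrac12\T(\omega)+\int_\R J\dd x,
\end{equation}
with equality if~\eqref{eq:levels} holds almost everywhere.
\item[(ii)] For almost every $x$,
\begin{equation}\label{eq:column}
J(x)=\int_0^\infty\Big\{\tfrac12\Big(\chi_y-\sqrt{2B_c(\chi)^+}\Big)^2-B_c(\chi)^-\Big\}\dd y .
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
(i) We have $\phi\zeta-p-cq=\int_0^1(\Psi_c(Y(s))-\chi)\zeta_s\dd s$. The integrand is at most
\[
(\Psi_c(Y(s))-\chi)^+-(\Psi_c(Y(s))-\chi)\one_{\{y<Y(s)\}},
\]
with equality precisely under~\eqref{eq:levels}, and this expression has integral $F$. Inequality~\eqref{eq:lower} follows because $-\K=\frac12\|\phi\|^2-\int\phi\zeta$.

(ii) Let $\Sigma$ be a primitive of $\sqrt{2B_c^+}$, so that $\Sigma'(\Psi_c)=U_c$. From $\chi_y=U_c-\phi_y$ we get
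\[
\tfrac12\phi_y^2-F=\tfrac12\chi_y^2+B_c(\chi)-U_c^2+(U_c\phi)_y .
\]
This differs from the integrand in~\eqref{eq:column} by the $y$-derivative of $\Sigma(\Psi_c-\phi)-\Sigma(\Psi_c)+\Sigma'(\Psi_c)\phi$, a quantity which vanishes at $y=0$. If $\phi_y(x,\cdot)\in L^2$, then $\phi=o(y^{1/2})$ as $y\to\infty$. Since $\Sigma''(\Psi_c(y))=\Omega/U_c=O(1/y)$, the quantity is $O(\phi^2/y)$ and also vanishes at infinity.
\end{proof}

Wherever $\chi\geq0$ we define the streamline displacement $\theta$ by $\chi=\Psi_c(y-\theta)$. At points where $U_c(y-\theta)>0$,
\begin{equation}\label{eq:theta}
\chi_y-\sqrt{2B_c(\chi)}=-U_c(y-\theta)\theta_y,\qquad\phi_x=U_c(y-\theta)\theta_x .
\end{equation}
The term $B_c(\chi)^-$ vanishes where $\chi\geq0$, which gives the following threshold.

\begin{corollary}\label{cor:threshold}
If $\omega\in X$, $c\geq0$ and $\phi\leq cy$ throughout $\Pi$, then $\E(\omega)\geq-c\Q(\omega)$.
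\end{corollary}

\section{Strict subhomogeneity}\label{sec:sub}

\subsection*{Long-wave test functions}

\begin{lemma}\label{lem:test}
As $\mu\to0$ one has $I_\mu\leq\alpha\mu(I_\lw+o(1))$.
\end{lemma}

\begin{proof}
Extend the profile to $y<0$ by $\Omega=1$, $U=y$ and $\Psi=\frac12y^2$. Take $\eta(x)=\alpha w_\lw(x/L)>0$ and $\omega=\Omega(y-\eta(x))$, and put $h=\sup\eta=o(1)$. For $s<1$ the function $\zeta_s$ is the indicator of $\{Y(s)\leq y<Y(s)+\eta\}$, so $\Q(\omega)=\frac12\int\eta^2\dd x=\mu$.

The function $Z=U(y)-U(y-\eta)$ satisfies $Z_y=-\zeta$ and $0\leq Z\leq\eta\,\Omega(y-h)$. Therefore
\[
-\K(\omega)=\min_{f\in H}\Big(\tfrac12\|f\|^2-\int Zf_y\Big)=-\tfrac12\int Z^2+\tfrac12\mathcal D,\qquad\mathcal D=\min_{f\in H}\int\big((f_y-Z)^2+af_x^2\big).
\]
The quantity $\int_0^\infty(p-\frac12Z^2)\dd y$ depends only on the number $\eta(x)$ and vanishes when $\eta=0$. Its derivative with respect to $\eta$ is
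\[
\int_0^1\Big\{\Psi(Y(s)+\eta)-\Psi(Y(s))-\int_0^{Y(s)+\eta}Z\dd y\Big\}\dd s=-\Psi(-\eta)=-\tfrac12\eta^2 .
\]
Hence $\E(\omega)=\frac12\mathcal D-\frac16\alpha\mu\int w_\lw^3\dd x$, and it remains to show that
\begin{equation}\label{eq:D}
\mathcal D\leq(1+o(1))\,\alpha\mu\int|k|^{d-1}|\hat w_\lw|^2\dd k .
\end{equation}

Let $d=2$. The Dirichlet Green's function $G_k$ of $k^2-\partial_y^2$ on $(0,\infty)$ satisfies
\[
\partial_y\partial_{y'}G_k=\delta(y-y')-N_k,\qquad N_k=\tfrac12|k|\big(e^{-|k||y-y'|}+e^{-|k|(y+y')}\big)\in[0,|k|].
\]
After a Fourier transform in $x$, $\mathcal D$ is therefore the quadratic form in $\hat Z$ with kernel $N_k$. Minkowski's inequality gives
\[
\mathcal D^{1/2}\leq\int_0^\infty\|Z(\cdot,y)\|_{\dot H^{1/2}}\dd y\leq\|\eta\|_{\dot H^{1/2}}\int_0^\infty\Omega(y-h)\dd y=(1+h)\|\eta\|_{\dot H^{1/2}},
\]
because $Z(\cdot,y)$ is a function of $\eta$ with Lipschitz constant $\Omega(y-h)$. This is~\eqref{eq:D}.

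Let $d=3$. Take $f=\xi(y/L^2)\int_0^yZ$, where $0\leq\xi\leq1$ is smooth, equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. Then $|f_x|\leq|\eta'|\min(y,1+h)$ and $\int_0^\infty Z\dd y\leq(1+h)\eta$. Using $y\Omega\leq1$, we obtain
\[
\int af_x^2\leq(1+o(1))\log L\int_\R\eta'^2\dd x,\qquad\int(f_y-Z)^2\leq\frac{C\mu}{L^2}=o(\alpha\mu),
\]
and~\eqref{eq:D} follows from~\eqref{eq:scales}.
\end{proof}

\subsection*{Dilation}

\begin{lemma}\label{lem:sub}
For $\omega\in X$ and $\lambda>0$ the function $\omega^\lambda(x,y)=\omega(x/\lambda,y)$ satisfies
\begin{equation}\label{eq:dilation}
\Q(\omega^\lambda)=\lambda\Q(\omega),\qquad\E(\omega^\lambda)\leq\lambda\big(\E(\omega)-\tfrac12(1-\lambda^{-2})\T(\omega)\big).
\end{equation}
For every $\mu>0$ one has $-\infty<I_\mu<0$ and
\begin{equation}\label{eq:strict}
\E(\omega)>\frac{\Q(\omega)}\mu I_\mu\qquad\text{whenever }0<\Q(\omega)<\mu .
\end{equation}
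In particular $I_\mu$ is also the infimum of $\E$ over $\{\omega\in X:\Q(\omega)\leq\mu\}$.
\end{lemma}

\begin{proof}
The dilation multiplies $\Q$ and $\PP$ by $\lambda$. Inserting $f=\phi(x/\lambda,y)$ in the inequality $\K(\omega^\lambda)\geq\int(\omega^\lambda-\Omega)f-\frac12\|f\|^2$ gives~\eqref{eq:dilation}. If $\Q(\omega)>0$, then $\phi\neq0$ and so $\T(\omega)>0$. The choice $\lambda=\mu/\Q(\omega)$ now yields~\eqref{eq:strict}. By Lemma~\ref{lem:test} there are states of negative energy and arbitrarily small momentum, so~\eqref{eq:strict} shows that $I_\mu<0$. Finiteness follows from Proposition~\ref{prop:basic}(iii).
\end{proof}

\section{Properties of minimisers}\label{sec:minimisers}

The equation $-A\phi=\zeta$ implies the identity
\begin{equation}\label{eq:reynolds}
\zeta\phi_x=\tfrac12(\phi_y^2-a\phi_x^2)_x-(\phi_x\phi_y)_y .
\end{equation}
When integrating it by parts we use two facts: $\phi_x\phi_y$ is continuous and vanishes at $y=0$, and $\partial_y=\sqrt a\,\partial_r$.

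\begin{lemma}\label{lem:EL}
For each $\omega\in D_\mu$ there exists $c>0$ such that~\eqref{eq:levels} and~\eqref{eq:steady} hold almost everywhere, and $\omega(x+ct,y)$ is a weak solution of~\eqref{eq:euler}. Furthermore
\begin{equation}\label{eq:virial}
J(x)=\tfrac12\int_0^\infty a\phi_x^2\dd y\quad\text{for almost every }x,\qquad c\mu=\T(\omega)-I_\mu .
\end{equation}
\end{lemma}

\begin{proof}
The convexity of $\K$ gives $\E(\tilde\omega)-\E(\omega)\leq\PP(\tilde\omega)-\PP(\omega)-\int\phi(\tilde\omega-\omega)$. Thus $\omega$ minimises the convex functional $\PP(\tilde\omega)-\int\phi\tilde\zeta$ over the convex set $X$, subject to the convex constraint $\Q(\tilde\omega)\leq\mu$. Since $\Q(\Omega)=0<\mu$, the Kuhn--Tucker theorem provides $c\geq0$ such that $\omega$ minimises $\PP(\tilde\omega)+c\Q(\tilde\omega)-\int\phi\tilde\zeta$ over all of $X$. The value $\Gamma_c(\chi)$ satisfies~\eqref{eq:levels}, and we may substitute it for $\omega$ on any compact set without leaving $X$. By the pointwise calculation in Lemma~\ref{lem:column}(i), $\omega$ itself satisfies~\eqref{eq:levels} almost everywhere.

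Let $S$ be the union of the countably many level sets of $\chi$ which have positive measure. By Fubini's theorem
\begin{equation}\label{eq:null}
\chi\neq\Psi_c(Y(s))\quad\text{almost everywhere in }(0,1)\times(\Pi\setminus S),
\end{equation}
so $\omega=\Gamma_c(\chi)$ outside $S$. Since $\chi\in W^{2,2}_{\rm loc}(\Pi)$, we have $\omega=A\chi=0$ almost everywhere in $S$. There~\eqref{eq:levels} gives $0\leq\Gamma_c(\chi)\leq\omega=0$. This proves~\eqref{eq:steady}. It follows that $\omega\nabla\chi=\nabla(B_c(\chi))$, whence $(\omega\chi_y)_x=(\omega\chi_x)_y$, which is the travelling-wave equation.

Now $F=\phi\zeta-p-cq$ is integrable and $F_x=\zeta\phi_x$, so~\eqref{eq:reynolds} becomes
\[
\big(\tfrac12\phi_y^2-\tfrac12a\phi_x^2-F\big)_x=(\phi_x\phi_y)_y .
\]
Test this with $g(x)\xi(r/n)$, where $g\in C_c^\infty(\R)$ and $\xi$ is the cut-off function used above, and let $n\to\infty$. We find that $J-\frac12\int a\phi_x^2\dd y$ is independent of $x$. Being integrable, it is zero. Equality in~\eqref{eq:lower} then gives $I_\mu+c\mu=\T(\omega)$, and in particular $c>0$.
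\end{proof}

\begin{lemma}\label{lem:shape}
Each $\omega\in D_\mu$ satisfies $\zeta\geq0$ and $\phi>0$. After a translation both functions are symmetric decreasing in $x$. The set $\{\chi<0\}$ is bounded and not empty.
\end{lemma}

\begin{proof}
Let $\omega_1=\max(\omega,\Omega)$ and $\omega_2=\min(\omega,\Omega)$. The functionals $\Q$ and $\PP$ are additive under this splitting. The maximum principle gives $\phi_{\omega_1}\geq0\geq\phi_{\omega_2}$, so that $\K(\omega)\leq\K(\omega_1)+\K(\omega_2)$. Hence $I_\mu\geq\E(\omega_1)+\E(\omega_2)$, and by~\eqref{eq:strict} one of $\omega_1,\omega_2$ equals $\Omega$. If $\omega_1=\Omega$, then $\phi\leq0$ and Corollary~\ref{cor:threshold} gives $I_\mu\geq0$, which is false. Thus $\zeta\geq0$, and $\phi>0$ by the strong maximum principle.

For almost every $y$ the function $q(y,\cdot)$ is strictly increasing on $[\Omega(y),1]$, so the superlevel sets of $\zeta(\cdot,y)$ have finite measure. Symmetric decreasing rearrangement of $\zeta$ in $x$ preserves $X$, $\Q$ and $\PP$. The Green's function of $-A$ is positive and strictly decreasing in $|x-x'|$. Apply the strict Riesz inequality~\cite[Theorem 3.9]{LL} to each pair of slices $\zeta(\cdot,y)$, $\zeta(\cdot,y')$. It shows that rearrangement increases $\K$ unless almost all slices are already symmetric decreasing about a common point, which we take to be $x=0$. The Green's representation transfers this property to $\phi$.

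The set $\{\chi<0\}\subset\{\phi/y>c\}$ is bounded by Proposition~\ref{prop:reg}. Suppose that it is empty. Then $\theta$ is defined everywhere and $\theta(x,0)=0$, so~\eqref{eq:column}, \eqref{eq:theta} and~\eqref{eq:virial} give
\[
\int_0^\infty a\phi_x^2\dd y=2J(x)\geq c^2\theta(x,1)^2
\]
for almost every $x$. By~\eqref{eq:zetabound}, $\curl v$ is square integrable over the slab $|x|<2$. Hence $v\in H^1(\{|x|<1\})$, and the left-hand side is continuous in $x$. It vanishes at $x=0$ by symmetry, whereas $\theta(0,1)>0$ because $\phi>0$. This is a contradiction.
\end{proof}

\section{Concentration-compactness}\label{sec:cc}

We now prove Theorem~\ref{thm:main}(ii). Part (i) then follows from Lemmata~\ref{lem:EL} and~\ref{lem:shape} and Proposition~\ref{prop:reg}. Let $\{\omega_n\}$ be as in part (ii), and write $\phi_n=\phi_{\omega_n}$. We pass to subsequences without changing notation.

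\begin{lemma}[No vanishing]
After translations in $x$, the sequence $\omega_n$ converges weak-$*$ in $L^\infty(\Pi)$ to some $\omega\in X$ with $0<\Q(\omega)\leq\mu$, and $\phi_n\rightharpoonup\phi_\omega$ in $H$.
\end{lemma}

\begin{proof}
Put $c_0=|I_\mu|/(2\mu)$. For large $n$ we have $\E(\omega_n)<-c_0\Q(\omega_n)$, so Corollary~\ref{cor:threshold} gives points with $\phi_n(x_n,y_n)>c_0y_n$. We translate so that $x_n=0$. By Proposition~\ref{prop:reg} the sequence $y_n$ is bounded, and $\phi_n/y$ converges locally uniformly in $\overline\Pi$ to a function which is not identically zero.

Let $\omega$ be a weak-$*$ limit of $\omega_n$. The functionals $\Q$ and $\PP$ have non-negative convex integrands and are thus weak-$*$ lower semicontinuous, so $\Q(\omega)\leq\mu$. The weak limit of $\phi_n$ in $H$ solves $-A\phi=\omega-\Omega$ and is not zero. Therefore $\Q(\omega)>0$.
\end{proof}

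\begin{lemma}[No dichotomy]\label{lem:dich}
One has $\omega\in D_\mu$, $\Q(\omega_n)\to\mu$ and $\phi_n\to\phi$ in $H$.
\end{lemma}

\begin{proof}
Let $\Pi_j$ be increasing compact sets which exhaust $\Pi$. For fixed $j$, Rellich's theorem gives $(\omega_n-\Omega)\one_{\Pi_j}\to\zeta\one_{\Pi_j}$ in the dual space $H'$. By Proposition~\ref{prop:basic}(iii), $\zeta\one_{\Pi_j}\to\zeta$ in $H'$ as $j\to\infty$. We can therefore choose $j_n\to\infty$ so slowly that the states
\[
\omega_n^{(1)}=\Omega+(\omega_n-\Omega)\one_{\Pi_{j_n}},\qquad\omega_n^{(2)}=\Omega+(\omega_n-\Omega)\one_{\Pi\setminus\Pi_{j_n}}
\]
satisfy $\phi_n^{(1)}\to\phi$ and $\phi_n^{(2)}\rightharpoonup0$ in $H$. Both states lie in $X$, and $\omega_n^{(1)}\to\omega$ weak-$*$. The functionals $\Q$ and $\PP$ are additive under the splitting, while
\[
\K(\omega_n)=\K(\omega)+\K(\omega_n^{(2)})+o(1).
\]
By lower semicontinuity we may assume that $\Q(\omega_n^{(2)})\to\mu_2\leq\mu-\Q(\omega)<\mu$. Lower semicontinuity of $\PP$ and~\eqref{eq:strict} now give
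\[
I_\mu\geq\E(\omega)+\liminf\E(\omega_n^{(2)})\geq\E(\omega)+\frac{\mu_2}\mu I_\mu\geq\E(\omega)+\Big(1-\frac{\Q(\omega)}\mu\Big)I_\mu .
\]
Thus $\E(\omega)\leq\Q(\omega)I_\mu/\mu$, which by~\eqref{eq:strict} forces $\Q(\omega)=\mu$ and $\omega\in D_\mu$. It follows that $\mu_2=0$, so $\phi_n^{(2)}\to0$ in $H$.
\end{proof}

\begin{lemma}
One has $\dist(\omega_n,\omega)\to0$.
\end{lemma}

\begin{proof}
Let $c$, $\chi$ and $S$ be associated with $\omega$ as in Lemma~\ref{lem:EL}. By~\eqref{eq:levels},
\[
\int_\Pi\int_0^1|\chi-\Psi_c(Y(s))|\,|\zeta_{n,s}-\zeta_s|\dd s=(\PP+c\Q)(\omega_n)-(\PP+c\Q)(\omega)-\int\phi(\omega_n-\omega).
\]
The right-hand side tends to zero by Lemma~\ref{lem:dich}, because $\PP=\E+\K$. In view of~\eqref{eq:null}, $\zeta_{n,s}\to\zeta_s$ locally in measure on $(0,1)\times(\Pi\setminus S)$. The same holds on $(0,1)\times S$, since there $\omega=0$ and $\int_0^1|\zeta_{n,s}-\zeta_s|\dd s=\omega_n\rightharpoonup0$.

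The non-negative functions $(y-Y(s))\zeta_{n,s}$ thus converge locally in measure, and their integrals $\Q(\omega_n)$ converge to the integral of the limit. By Scheff\'e's lemma they converge in $L^1$.
\end{proof}

\section{Consequences of the existence theory}\label{sec:conseq}

In both limits the wave speed is read off from the behaviour of $I_\mu$.

\begin{lemma}\label{lem:speed}
Suppose that $I_{\lambda\mu}/I_\mu\to\lambda^\tau$ for every $\lambda>0$, either as $\mu\to0$ or as $\mu\to\infty$. Then in the same limit $c=(\tau+o(1))|I_\mu|/\mu$ uniformly over $D_\mu$.
\end{lemma}

\begin{proof}
Inequality~\eqref{eq:dilation} gives $\frac12(1-\lambda^{-2})\T(\omega)/|I_\mu|\leq\lambda^{\tau-1}-1+o(1)$. Letting $\lambda\to1$ from each side, we find that $\T(\omega)/|I_\mu|\to\tau-1$. Now use~\eqref{eq:virial}.
\end{proof}

\subsection*{Convergence to long waves}

The dispersion in the limit comes from the following symbol.

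\begin{proposition}\label{prop:symbol}
Fix $\delta>0$ and let
\[
n(k)=\inf\Big\{\int_\delta^\infty U(y/2)^2\big(|f'|^2+ak^2|f|^2\big)\dd y:\ f(\delta)=1\Big\}.
\]
As $\mu\to0$ one has $n(k/L)/\alpha\geq|k|^{d-1}-o(1)$ uniformly on bounded sets, and $n(k/L)/\alpha\geq|k|/C_\delta$ for $|k|\geq1$.
\end{proposition}

\begin{proof}
Let $n_t(k)$ be the corresponding infimum over $(t,\infty)$ without the weight. If $d=2$, then $n_t(k)=|k|$. If $d=3$, the minimiser is a multiple of $rK_1(|k|r)$, and
\[
n_t(k)=\frac{|k|K_0(|k|\sqrt{2t})}{\sqrt{2t}\,K_1(|k|\sqrt{2t})},
\]
where $K_0$ and $K_1$ are modified Bessel functions. In that case $n_t(k)\sim k^2\log(1/|k|)$ as $k\to0$, and $n_t(k)/|k|$ is comparable to $\min\{1,|k|\log(e+1/|k|)\}$, which is non-decreasing in $|k|$.

The second assertion now follows from $n\geq U(\delta/2)^2n_\delta$. For the first, split the integral at $t>\delta$ and minimise over the value $f(t)$. This gives
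\[
\frac1{n(k)}\leq\frac t{U(\delta/2)^2}+\frac1{U(t/2)^2n_t(k)}.
\]
Let $k\to0$ and then $t\to\infty$.
\end{proof}

\begin{theorem}\label{thm:small}
As $\mu\to0$ one has $I_\mu=\alpha\mu(I_\lw+o(1))$. Moreover, for each $y_\star>0$,
\[
\big\|\alpha^{-1}\phi(L\,\cdot\,,y_\star)-U(y_\star)w_\lw\big\|_{L^2(\R)}\to0,\qquad c=\alpha(\nu+o(1))
\]
uniformly over the even elements of $D_\mu$.
\end{theorem}

\begin{proof}
Consider any sequence $\mu\to0$ and any even $\omega\in D_\mu$. Propositions~\ref{prop:basic} and~\ref{prop:reg} show that $\sup\phi/y\to0$. Fix $\delta\in(0,y_\star)$ so small that $\kappa=U(\delta)/\delta>\frac34$. Note that $U(y)\geq\kappa y$ on $[0,\delta]$ and that $\kappa\to1$ as $\delta\to0$.

We apply Lemma~\ref{lem:column} with parameter $0$ in place of the wave speed, so that $\chi=\Psi-\phi$. For small $\mu$ we have $\chi>0$ in $\{y\geq\delta\}$. There the convexity of $\Psi$ gives $0<\theta\leq y\phi/\Psi=o(1)y$. Put $\Theta=\theta(\cdot,\delta)$.

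\emph{Step 1: the cubic term.} Fix $x$ and let $y_0$ be the largest zero of $\chi(x,\cdot)$ in $[0,\delta]$. On $(0,y_0)$ the integrand in~\eqref{eq:column} is at least $\frac12f'^2-f$, where $f=\chi^-$ vanishes at both ends. This interval therefore contributes at least $-y_0^3/24$.

On $(y_0,\delta]$ the function $h=y-\theta$ takes values in $(0,\delta)$, and $h(y_0)=0$. By~\eqref{eq:theta} the integrand is at least $\frac12\kappa^2h^2(1-h')^2$. Let $b=(y_0-\Theta)^+$. If $b>0$, then $\delta-y_0=h(\delta)-b$. Integrating the elementary inequality
\[
\tfrac12h^2(1-h')^2\geq h\big(\sqrt{h^2+b^2}-h\big)h'-\tfrac12b^2
\]
then gives
\[
\int_{y_0}^\delta\tfrac12h^2(1-h')^2\dd y\geq\tfrac12b^3-\tfrac12\int_0^\infty\big(\sqrt{t^2+b^2}-t\big)^2\dd t=\tfrac16b^3 .
\]
This bound is trivial if $b=0$. By convexity, $y_0^3\leq(b+\Theta)^3\leq t^{-2}b^3+(1-t)^{-2}\Theta^3$ for $t\in(0,1)$. Taking $t=1/(2\kappa)$, we see that $(0,\delta)$ contributes at least $-\frac16\kappa_1\Theta^3$ to $J(x)$, where $\kappa_1=\kappa^2/(2\kappa-1)^2$. Hence~\eqref{eq:lower} and~\eqref{eq:theta} yield
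\begin{equation}\label{eq:reduced}
I_\mu\geq\frac12\int_{y>\delta}U(y/2)^2(\theta_y^2+a\theta_x^2)-\frac{\kappa_1}6\int_\R\Theta^3\dd x .
\end{equation}

\emph{Step 2: the constraint.} Apply Lemma~\ref{lem:column} again, now with a fixed parameter $c'>0$. For small $\mu$ the corresponding displacement $\tilde\theta$ is defined throughout $\Pi$, and $0\leq\tilde\theta\leq\phi/c'=o(1)y$. Since $I_\mu<0$, the Cauchy--Schwarz inequality gives
\[
c'\mu\geq\frac{1-o(1)}2\int_{y<\delta}(c'+\kappa y)^2\tilde\theta_y^2\geq\frac{1-o(1)}2\,c'\kappa\int_\R\tilde\theta(x,\delta)^2\dd x .
\]
Moreover $U(\delta-\Theta)\Theta\leq\phi(\cdot,\delta)\leq(U(\delta)+c')\tilde\theta(\cdot,\delta)$, and $\Theta\to0$ uniformly. As $c'$ is arbitrary, the function $w=\alpha^{-1}\Theta(L\,\cdot)$ satisfies
\begin{equation}\label{eq:mass}
\tfrac12\|w\|_{L^2}^2\leq\kappa^{-1}+o(1).
\end{equation}

\emph{Step 3: the limit.} By~\eqref{eq:reduced} and Plancherel's theorem,
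\[
0>\frac{I_\mu}{\alpha\mu}\geq\frac12\int\frac{n(k/L)}\alpha|\hat w|^2\dd k-\frac{\kappa_1}6\int w^3\dd x .
\]
Proposition~\ref{prop:symbol}, estimate~\eqref{eq:mass} and the inequality $\|w\|_{L^3}^3\leq C\|w\|_{L^2}^2\|w\|_{\dot H^{1/2}}$ show that $\|w\|_{H^{1/2}}\leq C_\delta$. The first integral in~\eqref{eq:reduced} is then at most $C_\delta\alpha\mu$, so that $\|\theta(\cdot,y_\star)-\Theta\|_{L^2}^2=o(\mu)$. Since $\phi(\cdot,y_\star)=(U(y_\star)+o(1))\theta(\cdot,y_\star)$, we obtain
\begin{equation}\label{eq:trace}
\big\|\alpha^{-1}\phi(L\,\cdot\,,y_\star)-U(y_\star)w\big\|_{L^2}=o(1).
\end{equation}
Let $w_N$ be the part of $w$ with frequencies $|k|\leq N$. Then $\|w-w_N\|_{L^2\cap L^3}\leq C_\delta N^{-1/3}$, and Proposition~\ref{prop:symbol} gives
\[
\frac12\int|k|^{d-1}|\hat w_N|^2\dd k-\frac{\kappa_1}6\int w_N^3\dd x\leq\frac{I_\mu}{\alpha\mu}+C_\delta N^{-1/3}+o(1).
\]

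Choose $N=N(\delta)$ with $C_\delta N^{-1/3}\leq\delta$, and let $\delta\to0$ so slowly along the sequence that the $o(1)$ terms here and in~\eqref{eq:mass}, \eqref{eq:trace} still tend to zero. The resulting functions $w_N$ are bounded in $H^{(d-1)/2}$. By Lemma~\ref{lem:test} they satisfy
\[
\tfrac12\|w_N\|_{L^2}^2\leq1+o(1),\qquad\E_\lw(w_N)\leq\frac{I_\mu}{\alpha\mu}+o(1)\leq I_\lw+o(1).
\]
Theorem~\ref{thm:model} now shows that $\frac12\|w_N\|_{L^2}^2\to1$, that $I_\mu/(\alpha\mu)\to I_\lw$, and that a subsequence of $w_N$ converges to $w_\lw$ after translations. With~\eqref{eq:trace} this proves the convergence of $\phi$ up to translations. These can be omitted, because $\phi(\cdot,y_\star)$ and $w_\lw$ are symmetric decreasing and rearrangement does not increase distances in $L^2$. The convergence is uniform because the sequence was arbitrary.

Finally $\alpha(\lambda\mu)/\alpha(\mu)\to\lambda^\gamma$, so Lemma~\ref{lem:speed} applies with $\tau=1+\gamma$.
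\end{proof}

\subsection*{Convergence to isolated vortices}

At large momentum the limiting problem is the one with $U\equiv0$ and $Y\equiv0$, namely
\[
K_\infty=\sup\Big\{\tfrac12\|f\|_{H'}^2:\ 0\leq f\leq1,\ \int yf=1\Big\}.
\]
Let $V\subset H$ be the set of stream functions $(-A)^{-1}f$ of its maximisers. For $U\equiv0$ the inequality $I_\mu<0$ is trivial, and so is Corollary~\ref{cor:threshold}, because $\K=\frac12\int f\phi$. Propositions~\ref{prop:basic} and~\ref{prop:reg}, Lemmata~\ref{lem:column}(i), \ref{lem:sub} and~\ref{lem:EL} and Section~\ref{sec:cc} then hold with the same proofs, with $\Gamma_c=\one_{(-\infty,0)}$. Thus Theorem~\ref{thm:main}(ii) applies to this problem, and each $\phi\in V$ solves
\begin{equation}\label{eq:patch}
-A\phi=\one_{\{\phi>cy\}}\qquad\text{for some }c>0.
\end{equation}

These limiting objects are known. For $d=2$ they are the energy-maximising Sadovskii vortex patches of~\cite{CJS,ACJSW}. For $d=3$, Amick \& Fraenkel~\cite{AF} proved that every non-zero solution of~\eqref{eq:patch} in $H$ is a translate of Hill's spherical vortex; the constraint fixes its radius at $(15/2)^{1/5}$.

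\begin{theorem}\label{thm:large}
Let $\ell=\mu^{1/(2d-1)}$ and $(S_\mu\phi)(x,y)=\ell^{2-2d}\phi(\ell x,\ell^{d-1}y)$. As $\mu\to\infty$,
\[
\sup_{\omega\in D_\mu}\ \inf_{\phi_\infty\in V}\|S_\mu\phi_\omega-\phi_\infty\|\to0,\qquad I_\mu=-(K_\infty+o(1))\mu^{2\sigma},
\]
and $c=(2\sigma K_\infty+o(1))\mu^{2\sigma-1}$ uniformly over $D_\mu$.
\end{theorem}

\begin{proof}
The scaling preserves the values of $A\phi$, divides $\int y|A\phi|$ by $\mu$, and divides $\|\phi\|$ by $\mu^\sigma$. Let $f$ attain $K_\infty$ and set $\tilde\omega=\max\{\Omega,f(x/\ell,y/\ell^{d-1})\}$. Then $\PP(\tilde\omega)\leq\Q(\tilde\omega)\leq\mu$. The rescaled disturbance $(f-\Omega(\ell^{d-1}y))^+$ tends to $f$ in $L^1(y\dd x\dd y)$, and hence in $H'$. Since $2\sigma>1$, every $\omega\in D_\mu$ satisfies
\begin{equation}\label{eq:big}
\K(\omega)\geq-I_\mu\geq-\E(\tilde\omega)=(K_\infty+o(1))\mu^{2\sigma}.
\end{equation}

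Given $\omega\in D_\mu$, put $\Lambda=\mu^{1/6}$ and $g=\int_0^1\zeta_s\one_{\{y>\Lambda Y(s)\}}\dd s$. Then $0\leq g\leq1$ and $\int yg\leq\mu\Lambda/(\Lambda-1)$. Proposition~\ref{prop:basic}(ii) gives
\[
\|\zeta-g\|_{H'}\leq2(\Lambda\mu)^{1/2}=o(\mu^\sigma).
\]
Hence $\K(\omega)\leq(K_\infty+o(1))\mu^{2\sigma}$, which together with~\eqref{eq:big} determines $I_\mu$. Along any sequence $\mu\to\infty$, the rescaled functions $g$ satisfy the hypotheses of Theorem~\ref{thm:main}(ii) for the limiting problem. This proves the convergence, and Lemma~\ref{lem:speed} with $\tau=2\sigma$ gives the speed.
\end{proof}

\subsection*{Stability}

By a \emph{solution} of~\eqref{eq:euler} we mean a bounded, weak-$*$ continuous map $\omega:\R\to L^\infty(\Pi)$ such that $\omega-\Omega=-A\phi$ with $\phi(t)$ locally bounded in $H$, and
\[
\omega_t+(\psi_y\omega)_x-(\psi_x\omega)_y=0,\qquad\psi=\Psi-\phi,
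\]
in the sense of distributions. The next result is proved in the appendix.

\begin{proposition}\label{prop:ivp}
Every $\omega_0\in X_M$ is the initial value of a solution. Every solution with this initial value remains in $X_M$ and conserves $\Q$, $\E$ and $\int(\omega-1)^+$.
\end{proposition}

\begin{theorem}[Stability]\label{thm:stab}
Let $\mu>0$, $M\geq1$ and $\varepsilon>0$. There exists $\delta>0$ such that every solution of~\eqref{eq:euler} with
\[
\omega(0)\in X_M,\qquad\dist(\omega(0),D_\mu)+\int(\omega(0)-1)^+<\delta
\]
satisfies $\dist(\omega(t),D_\mu)<\varepsilon$ for all $t\in\R$.
\end{theorem}

\begin{proof}
Otherwise there are solutions with $\delta=1/n$ whose values $\omega_n$ at suitable times satisfy $\dist(\omega_n,D_\mu)\geq\varepsilon$. Write $e_n=(\omega_n-1)^+$. Propositions~\ref{prop:basic}(iii) and~\ref{prop:ivp} give
\[
\Q(\omega_n)\to\mu,\qquad\E(\omega_n)\to I_\mu,\qquad\int e_n\to0 .
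\]
The truncation $\tilde\omega_n=\min(\omega_n,1)$ lies in $X$ and satisfies
\[
\PP(\tilde\omega_n)\leq\PP(\omega_n),\qquad\dist(\omega_n,\tilde\omega_n)=\int ye_n=\Q(\omega_n)-\Q(\tilde\omega_n).
\]
Take $m=4$ in Proposition~\ref{prop:basic}(i), so that $\beta<3$. H\"older's inequality gives
\[
\|e_n\|_{H'}^{4/3}\leq C_M\int y^{\beta/3}e_n\leq C_M\Big(\int ye_n\Big)^{\beta/3}\Big(\int e_n\Big)^{1-\beta/3}\to0 .
\]
Therefore $\limsup\Q(\tilde\omega_n)\leq\mu$ and $\limsup\E(\tilde\omega_n)\leq I_\mu$. By Theorem~\ref{thm:main}(ii), $\dist(\tilde\omega_n,D_\mu)\to0$ along a subsequence. In particular $\Q(\tilde\omega_n)\to\mu$, so $\dist(\omega_n,\tilde\omega_n)\to0$, and we have a contradiction.
\end{proof}

\section*{Appendix}

We prove Proposition~\ref{prop:ivp}. Write the velocity in $\R^d$ as $u=\bar u+v$, where $\bar u$ is the parallel flow. Its gradient is bounded, since $|\nabla\bar u|=a^{-1/2}\Omega\leq\sqrt2$. All bounds below are locally uniform in time.

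For any solution, $v\in L^2$ and $|\curl v|\leq C(1+r)$. Interior estimates on balls of radius $(1+r)^{-2/5}$ give
\begin{equation}\label{eq:growth}
|u|\leq C(1+r)^{3/5}.
\end{equation}
In addition $u$ is locally log-Lipschitz and lies in $W^{1,m}_{\rm loc}$ for all $m<\infty$. It therefore generates a global measure-preserving flow. By uniqueness for the linear transport equation~\cite{DL}, $\omega$ is constant along trajectories. This preserves the bounds $0\leq\omega\leq M$ and the integral $\int(\omega-1)^+$.

\emph{Momentum.} Along trajectories $\dot y=\phi_x$, while $\partial_yq=\zeta$ and $\partial_yp=U\zeta$ at fixed $\omega$. The material derivatives of $q$ and $p$ are thus $\zeta\phi_x$ and $U\zeta\phi_x$. Let $W_n=(1+(x^2+r^2)/n^2)^{-3}$. Then $W_nq$ is integrable because $q\leq1+My$, and $(1+|u|)|\nabla W_n|\leq Cn^{-2/5}W_n$ by~\eqref{eq:growth}. Using~\eqref{eq:reynolds}, we obtain
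\[
\Big|\frac{\mathrm d}{\mathrm dt}\int W_nq\Big|\leq Cn^{-2/5}\Big(\int W_nq+\|\phi\|^2\Big).
\]
Gronwall's inequality and the limit $n\to\infty$ show that $\Q$ is finite and constant. The same calculation for $p$ gives
\begin{equation}\label{eq:exchange}
\frac{\mathrm d}{\mathrm dt}\PP=\int\Omega\phi_x\phi_y .
\end{equation}

\emph{Energy.} Proposition~\ref{prop:reg} now shows that $u$ is bounded, so $u\otimes u-\bar u\otimes\bar u\in L^2$. Let $P\in L^2$ be the pressure obtained from this tensor by Riesz transforms. Then
\[
v_t+u\cdot\nabla v+v\cdot\nabla\bar u+\nabla P=0,
\]
because the time integral of the left-hand side lies in $H^{-1}(\R^d)$ and has zero divergence and curl. Each term lies in $L^m_{\rm loc}$, so we may multiply by $W_nv$, integrate, and let $n\to\infty$. Since $-(v\cdot\nabla\bar u)\cdot v=\Omega\phi_x\phi_y$, the derivative of $\K$ equals the right-hand side of~\eqref{eq:exchange}. Hence $\E$ is constant.

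\emph{Existence.} Approximate $U$ locally uniformly by smooth profiles $U_n$ with $U_n'\in C_c^\infty(0,\infty)$, keeping $U_n$ and $(1+y)U_n'$ uniformly bounded. Approximate the initial disturbance by smooth, compactly supported velocity fields with the same symmetry, keeping $\|\phi\|$ and $\|A\phi\|_{L^\infty}$ bounded. For $d=2$ this is done by cutting off and mollifying the odd extension of $\phi$. For $d=3$ one does the same to $\phi/r^2$, which as a function on $\R\times\R^4$ is bounded and has Laplacian $A\phi$.

The equation for $v$ differs from the usual Euler equation by linear terms with smooth, bounded coefficients. The standard $H^s$ energy estimates~\cite[Chapter 3]{MB} therefore give a smooth solution, which persists as long as $\curl v$ is bounded. Here $\omega$ is transported and $\|v(t)\|_{L^2}\leq e^{C|t|}\|v(0)\|_{L^2}$. By~\eqref{eq:growth} the support of $\omega$ stays bounded in $r$ on bounded time intervals. Thus $\curl v$ stays bounded, and the approximate solutions are global.

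The bounds on $\|\omega\|_{L^\infty}$ and $\|v\|_{L^2}$ do not depend on $n$. By the transport equation a subsequence of the vorticities converges weak-$*$, locally uniformly in $t$. By elliptic estimates the velocities then converge locally uniformly, and the limit is a solution with initial value $\omega_0$.\qed

\begin{thebibliography}{99}\small

\bibitem{AC} Abe K and Choi K 2022 Stability of Lamb dipoles \emph{Arch. Ration. Mech. Anal.} {\bf 244} 877--917

\bibitem{ACJSW} Abe K, Choi K, Jeong I-J, Sim Y-J and Woo K 2025 Existence and stability of Sadovskii vortices: from vortex patches to regular vorticity, preprint

\bibitem{Albert} Albert J P 1999 Concentration compactness and the stability of solitary-wave solutions to nonlocal equations \emph{Contemp. Math.} {\bf 221} 1--29

\bibitem{AF} Amick C J and Fraenkel L E 1986 The uniqueness of Hill's spherical vortex \emph{Arch. Ration. Mech. Anal.} {\bf 92} 91--119

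\bibitem{AT} Amick C J and Toland J F 1991 Uniqueness and related analytic properties for the Benjamin--Ono equation --- a nonlinear Neumann problem in the plane \emph{Acta Math.} {\bf 167} 107--126

\bibitem{Benjamin} Benjamin T B 1976 The alliance of practical and analytical insights into the nonlinear problems of fluid mechanics \emph{Lecture Notes in Mathematics} {\bf 503} 8--29

\bibitem{BM} Broadbent E G and Moore D W 1985 Waves of extreme form on a layer of uniform vorticity \emph{Phys. Fluids} {\bf 28} 1561--1563

\bibitem{BNL} Burton G R, Nussenzveig Lopes H J and Lopes Filho M C 2013 Nonlinear stability for steady vortex pairs \emph{Commun. Math. Phys.} {\bf 324} 445--463

\bibitem{Choi} Choi K 2024 Stability of Hill's spherical vortex \emph{Commun. Pure Appl. Math.} {\bf 77} 52--138

\bibitem{CJS} Choi K, Jeong I-J and Sim Y-J 2025 On existence of Sadovskii vortex patch: a touching pair of symmetric counter-rotating uniform vortices \emph{Ann. PDE} {\bf 11}

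\bibitem{DL} DiPerna R J and Lions P L 1989 Ordinary differential equations, transport theory and Sobolev spaces \emph{Invent. Math.} {\bf 98} 511--547

\bibitem{EGW} Ehrnstr\"om M, Groves M D and Wahl\'en E 2012 On the existence and stability of solitary-wave solutions to a class of evolution equations of Whitham type \emph{Nonlinearity} {\bf 25} 2903--2936

\bibitem{GLQ} Guo D, Luo X and Qin G 2026 Flexibility and rigidity for the Couette flow in the infinite channel, arXiv:2605.19971

\bibitem{HN} Hamel F and Nadirashvili N 2017 Shear flows of an ideal fluid and elliptic equations in unbounded domains \emph{Commun. Pure Appl. Math.} {\bf 70} 590--608

\bibitem{HJ} Higuera F J and Jim\'enez J 1994 Solitary waves on a vorticity layer \emph{J. Fluid Mech.} {\bf 264} 303--319

\bibitem{HT} Huang D and Tong J 2025 Steady contiguous vortex-patch dipole solutions of the 2D incompressible Euler equation \emph{Arch. Ration. Mech. Anal.} {\bf 249}

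\bibitem{HXZ} Huang Y, Xie C and Zhang C 2026 Flexibility and rigidity of steady states of the two-dimensional Euler equations in an infinite channel, arXiv:2608.25859

\bibitem{LL} Lieb E H and Loss M 2001 \emph{Analysis}, 2nd edn. Providence, R.I.: American Mathematical Society

\bibitem{Lions} Lions P L 1984 The concentration-compactness principle in the calculus of variations. The locally compact case, part 1 \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} {\bf 1} 109--145

\bibitem{MB} Majda A J and Bertozzi A L 2002 \emph{Vorticity and Incompressible Flow}. Cambridge: Cambridge University Press

\bibitem{MSW} Matthies K, Sewell J and Wheeler M H 2024 Solitary solutions to the steady Euler equations with piecewise constant vorticity in a channel \emph{J. Differ. Equ.} {\bf 400} 376--422

\bibitem{MS} McIntyre M E and Shepherd T G 1987 An exact local conservation theorem for finite-amplitude disturbances to non-parallel shear flows, with remarks on Hamiltonian structure and on Arnol'd's stability theorems \emph{J. Fluid Mech.} {\bf 181} 527--565

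\bibitem{Modica} Modica L 1987 The gradient theory of phase transitions and the minimal interface criterion \emph{Arch. Ration. Mech. Anal.} {\bf 98} 123--142

\bibitem{SB} Smith F T and Burggraf O R 1985 On the development of large-sized short-scaled disturbances in boundary layers \emph{Proc. R. Soc. Lond. A} {\bf 399} 25--55

\bibitem{TEW} Turkington B, Eydeland A and Wang S 1991 A computational method for solitary internal waves in a continuously stratified fluid \emph{Stud. Appl. Math.} {\bf 85} 93--127

\bibitem{ZR} Zhuk V I and Ryzhov O S 1982 Locally inviscid perturbations in a boundary layer with self-induced pressure \emph{Dokl. Akad. Nauk SSSR} {\bf 263} 56--59

\end{thebibliography}

\end{document}
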